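\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb RP}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fA}{\mathfrak A}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title[Algebraic representatives in equivariant bordism]
{Algebraic representatives in equivariant bordism and the equivariant Nash--Tognoli conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dovermann, Masuda and Petrie conjectured that every closed smooth manifold with an action of a compact Lie group is equivariantly diffeomorphic to a nonsingular real algebraic set. Equivalently, every equivariant unoriented bordism class should have an algebraic representative. We disprove this conjecture. A metacyclic group of order $32$ acts on a closed manifold of each dimension $m\ge4$ so that the bordism class contains no algebraic manifold. The obstruction is a characteristic number of a fixed surface, which intersection theory forces to vanish in the algebraic case. It shows that every nonbounding 2-torus manifold produces a counterexample, and it also yields one for the connected group $\mathrm U(32)$. In the other direction, we prove the conjecture for all compact abelian Lie groups, and for all finite groups in dimensions at most $3$. Thus $4$ is exactly the dimension in which algebraic realization of finite group actions begins to fail.
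\end{abstract}

\maketitle

\section{Introduction}

In this paper $G$ denotes a compact Lie group, and $G_n=(\Z_2)^n$ is the 2-torus of rank $n$. Manifolds and actions are smooth, and bordism is unoriented. An \emph{algebraic $G$-manifold} is a compact nonsingular $G$-invariant real algebraic subset of an orthogonal representation of $G$. A closed $G$-manifold is \emph{algebraically realizable} if it is equivariantly diffeomorphic to an algebraic $G$-manifold.

The search for preferred representatives is an old theme of bordism theory. L\"u and Tan \cite{lt} carried it out for the group $\mathcal Z_n(G_n)$ of classes of \emph{2-torus manifolds}, that is, of closed $n$-manifolds with effective $G_n$-actions. They found a small cover in each class, and they showed that generalized real Bott manifolds span the group. (See \cite{clt,hs} for later work on bordism of 2-torus actions.) These generators are iterated projectivizations of sums of line bundles, and so they are algebraic.

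For a general group there are no small covers, but one can still ask for algebraic representatives, and the answer matters outside bordism theory. Completing the work of Nash \cite{na}, Tognoli \cite{to} used Milnor's algebraic generators \cite{mi} of the bordism ring $\fN_*$ to prove that every closed manifold is diffeomorphic to a nonsingular real algebraic set. Dovermann, Masuda and Petrie \cite{dmp} showed that, equivariantly too, realizability depends only on the bordism class. They proposed the following statement (see also \cite{dm}).

\medskip
\noindent\textbf{Conjecture $(\star)$.} For every compact Lie group $G$, every closed $G$-manifold is algebraically realizable.

\begin{rem}
Dovermann and Masuda \cite{dm} proved $(\star)$ for semifree actions and for products of a group of odd order with a 2-torus. Dovermann, Masuda and Suh \cite{dms} added equivariant vector bundles to these results. Surfaces were studied by Kim and Masuda \cite{km}, and finite cyclic groups by Dovermann and Wasserman \cite{dw}. To our knowledge no counterexample was known, and the conjecture was open for general finite abelian groups.
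\end{rem}

We consider two questions.
\begin{enumerate}
\item[(Q1)] Does every equivariant bordism class have an algebraic representative?
\item[(Q2)] If not, for which groups and in which dimensions does $(\star)$ survive?
\end{enumerate}

The answer to (Q1) is no. A metacyclic group of order $32$ gives counterexamples in all dimensions $m\geq4$ (Theorem~\ref{main}). They are bundles over one surface, and any nonbounding 2-torus manifold can serve as the fiber if the group is enlarged by a 2-torus (Theorem~\ref{mono}). On (Q2), we prove $(\star)$ for all compact abelian Lie groups (Theorem~\ref{abelian}) and for all finite groups in dimensions at most $3$ (Theorem~\ref{low}).

The obstruction arises as follows. When a finite group acts on a real algebraic set, the real locus of the quotient variety is usually larger than the orbit space. For a fixed surface, the normal line bundles can exclude the extra points. The orbit space is then the whole real locus of a smooth projective surface, and intersection theory imposes a congruence on it. Smooth actions need not satisfy this congruence.

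Section~\ref{sec:state} recalls the reduction to bordism and states the main results. Section~\ref{sec:inv} defines the obstruction, Section~\ref{sec:van} proves that it vanishes on algebraic manifolds, and Section~\ref{sec:ex} constructs the counterexamples. Sections~\ref{sec:ab} and~\ref{sec:low} prove the two positive theorems. Section~\ref{sec:sum} contains a summary and some problems.

\section{The reduction to bordism and statements of main results}\label{sec:state}

\subsection{The reduction to bordism}
Let $\fN^G_m$ be the bordism group of all closed $m$-dimensional $G$-manifolds. Disjoint unions of algebraic $G$-manifolds can be embedded as algebraic $G$-manifolds. Hence the classes with an algebraic representative, possibly empty, form a subgroup $\fA^G_m$.

\begin{thm}[\cite{dmp}; see also \cite{dm,dms}]\label{reduction}
A closed $m$-dimensional $G$-manifold is algebraically realizable if and only if its class lies in $\fA_m^G$.
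\end{thm}

We use this theorem only for the positive results. We also need the following theorem of Stong \cite{st1}, in the form used in \cite{lt}.

\begin{thm}\label{stong}
If a 2-torus manifold represents a nonzero class of $\mathcal Z_n(G_n)$, then some faithful $n$-dimensional representation of $G_n$ is the tangent representation at an odd number of fixed points.
\end{thm}

Our reference for real algebraic geometry is \cite{bcr}. An \emph{algebraic $G$-bundle} over an algebraic $G$-manifold $X$ is an invariant subbundle of a product $X\times V$, with $V$ an orthogonal representation, such that the orthogonal projection onto the fiber over $x$ is a regular function of $x$. The tangent bundle is algebraic. So are sums, tensor products, determinants and regular pull-backs of algebraic bundles. The projectivization of an algebraic $G$-bundle is an algebraic $G$-manifold, and its tautological line bundle, always denoted by $\gamma$, is algebraic.

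\subsection{Statements of main results}
Let
$$\Gamma=\langle a,b\mid a^8=b^4=1,\ bab^{-1}=a^3\rangle,$$
a semidirect product $\Z_8\rtimes\Z_4$ of order $32$.

\begin{thm}\label{main}
For every $m\ge4$ there is a closed connected $m$-manifold with an effective $\Gamma$-action which is not equivariantly bordant to any algebraic $\Gamma$-manifold. For $m=4$ one can take an $\RP^2$-bundle over a closed surface. In particular, Conjecture $(\star)$ is false.
\end{thm}

\begin{rem}
For a finite group it is no restriction to require a linear action. If $G$ acts on an algebraic set by biregular maps, then $x\mapsto(g^{-1}x)_{g\in G}$ embeds the set equivariantly in a representation. So these manifolds are not the real loci of smooth projective real $\Gamma$-varieties either.
\end{rem}

\begin{thm}\label{mono}
Let $n\ge2$ and $G=\Gamma\times G_{n-2}$. There is a monomorphism
$$\mathcal Z_n(G_n)\longrightarrow \fN^G_{n+2}/\fA^G_{n+2}$$
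which sends a 2-torus manifold $N$ to a bundle with fiber $N$ over a fixed closed surface.
\end{thm}

\begin{cor}\label{connected}
Conjecture $(\star)$ fails for the unitary group $\mathrm U(32)$.
\end{cor}

The next two theorems show that commutativity, or one dimension less, removes every obstruction.

\begin{thm}\label{abelian}
If $G$ is a compact abelian Lie group, then every closed $G$-manifold is algebraically realizable.
\end{thm}

\begin{thm}\label{low}
If $G$ is finite, then every closed $G$-manifold of dimension at most $3$ is algebraically realizable.
\end{thm}

\section{Fixed surfaces and a bordism invariant}\label{sec:inv}

\subsection{Fixed points with a given tangent representation}

\begin{lem}\label{typed}
Let $X\subset V$ be an algebraic $G$-manifold, $A\subset G$ a finite subgroup, and $R$ a real representation of $A$. Then
$$X_R=\{x\in X^A\mid T_xX\cong R\}$$
is a compact nonsingular algebraic set. The $A$-isotypic summands of $TX|_{X_R}$ are algebraic subbundles of $X_R\times V$.
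\end{lem}

\begin{proof}
Let $p(x)$ be the orthogonal projection onto $T_xX$, which is regular in $x$. At a point $x$ of $X^A=X\cap V^A$, the character of $T_xX$ is $g\mapsto\operatorname{tr}(g\,p(x))$. Thus $X_R$ is cut out of $X^A$ by regular functions, and it is algebraic.

It is also a smooth manifold of dimension $e=\dim R^A$, so its local ring at any point $x$ has dimension at least $e$. Its Zariski tangent space at $x$ lies in $T_xX\cap V^A$, which has dimension $e$. Hence $x$ is a nonsingular point. Finally, the projections onto the isotypic summands are the products of $p(x)$ with the isotypic projections of $V$.
\end{proof}

\subsection{Admissible triples}

\begin{defn}
Let $G$ be a finite $2$-group, $H\cong G_n$ a central subgroup, and $\xi\colon G\to\Z_2$ a homomorphism. The triple $(G,H,\xi)$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] every involution of $G$ lies in $H$;
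\item[(A2)] $\xi(g)=0$ whenever $g$ is conjugate in $G$ to $g^{-1}$.
\end{enumerate}
\end{defn}

We write $W=G/H$. By (A2), $\xi$ vanishes on $H$, so we may regard it as an element of $H^1(BW;\Z_2)$. Both conditions pass to subgroups of $G$ containing $H$.

\begin{example}\label{gamma}
In $\Gamma$ the elements $a^4$ and $b^2$ are central. Put $H_0=\langle a^4,b^2\rangle\cong G_2$ and $\xi(a^ib^j)=i\bmod2$.

Suppose that $g=a^ib^j$ is conjugate to $g^{-1}$. Projecting to $\Gamma/\langle a\rangle\cong\Z_4$ shows that $j$ is even. The conjugates of $g$ are then $a^ib^j$ and $a^{3i}b^j$, while $g^{-1}=a^{-i}b^j$. Hence $4i\equiv0\pmod 8$, and $\xi(g)=0$. If moreover $g^2=1$, then $2i\equiv0\pmod8$ and $g\in H_0$.

So $(\Gamma,H_0,\xi)$ is admissible. It follows that $(\Gamma\times G_{n-2},H_0\times G_{n-2},\xi)$ is admissible as well, where $\xi$ is extended by zero on $G_{n-2}$.
\end{example}

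Fix an admissible triple. If $H$ acts trivially on a $G$-space, then it acts on each fiber of a real $G$-line bundle by a character $\rho\in\Hom(H,\{\pm1\})$. When this character is the same for all fibers, we call it the \emph{type} of the bundle.

\begin{lem}\label{free}
Let $F$ be a $G$-space on which $H$ acts trivially. Suppose that $F$ carries real $G$-line bundles $L_1,\dots,L_n$ whose types form a basis of $\Hom(H,\{\pm1\})$. Then $W$ acts freely on $F$.
\end{lem}

\begin{proof}
The action of a stabilizer $G_x$ on the fibers of the $L_i$ is a homomorphism $G_x\to\{\pm1\}^n$ which maps $H$ isomorphically onto the target. By (A1), its kernel contains no involution. Since $G$ is a $2$-group, the kernel is trivial, and $G_x=H$.
\end{proof}

\subsection{The invariant}
Call a real representation $\tau$ of $H$ \emph{odd} if $\tau^H=0$ and the characters which occur in $\tau$ with odd multiplicity span $\Hom(H,\{\pm1\})$. For instance, every faithful $n$-dimensional representation is odd.

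For an odd $\tau$ and a closed $G$-manifold $M$ of dimension $\dim\tau+2$, put
$$F_\tau(M)=\{x\in M^H\mid T_xM\cong\R^2\oplus\tau\},$$
where $H$ acts trivially on $\R^2$. This is a closed $G$-invariant surface. If $\rho$ has odd multiplicity in $\tau$, the determinant of the $\rho$-isotypic summand of $TM|_{F_\tau(M)}$ is a $G$-line bundle of type $\rho$. By Lemma~\ref{free}, $W$ acts freely on $F_\tau(M)$. So the closed surface $F_\tau(M)/W$ maps to $BW$, and we define
$$\theta_\tau(M)=\langle\xi^2,[F_\tau(M)/W]\rangle\in\Z_2 .$$

If $M$ bounds a compact $G$-manifold, the $H$-fixed points of that manifold with tangent representation $\R^3\oplus\tau$ form a compact $3$-manifold with boundary $F_\tau(M)$. It is a free $W$-manifold for the same reason. Therefore $\theta_\tau$ is a homomorphism
$$\theta_\tau\colon\fN^G_{\dim\tau+2}\longrightarrow\Z_2 .$$

\section{Vanishing of the invariant on algebraic manifolds}\label{sec:van}

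We begin with a parity statement for real surfaces. A bar denotes complex conjugation.

\begin{lem}\label{parity}
Let $Z$ be a smooth projective geometrically integral surface over $\R$, and let $\Lambda$ be a divisor on $Z$. Suppose that $-2\Lambda$ is linearly equivalent on $Z_\C$ to $C+\overline C$, where $C$ is an effective divisor which contains no real point and has no component in common with $\overline C$. Let $w$ be the first Stiefel--Whitney class of the real line bundle on $Z(\R)$ given by $\mathcal O(\Lambda)$. Then $\langle w^2,[Z(\R)]\rangle=0$.
\end{lem}

\begin{proof}
The intersection number of two divisors defined over $\R$ agrees modulo $2$ with the cup product of their classes on $Z(\R)$. Indeed, by bilinearity it suffices to check this for very ample divisors, represented by smooth real curves meeting transversally. The real intersection points compute the cup product, and the others occur in conjugate pairs. So we must show that $\Lambda^2$ is even.

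Put $D=C+\Lambda$. Then $\overline D$ is linearly equivalent to $-D$. Intersection numbers are invariant under conjugation, so $D$ has intersection number zero with every divisor defined over $\R$. This applies to $\Lambda$ and to the canonical divisor $K_Z$. By the Riemann--Roch theorem, $D^2\equiv D\cdot K_Z=0\pmod2$. Moreover
$$C\cdot\overline C=(D-\Lambda)\cdot(-D-\Lambda)=\Lambda^2-D^2 .$$
Conjugation acts freely on the finite set $C\cap\overline C$ and preserves intersection multiplicities. Hence $C\cdot\overline C$ is even, and so is $\Lambda^2$.
\end{proof}

\begin{prop}\label{key}
Let $(G,H,\xi)$ be admissible, and let $F$ be a $2$-dimensional algebraic $G$-manifold on which $H$ acts trivially. Suppose that $F$ carries algebraic $G$-line bundles $L_1,\dots,L_n$ whose types $\rho_1,\dots,\rho_n$ form a basis of $\Hom(H,\{\pm1\})$. Then $\langle\xi^2,[F/W]\rangle=0$.
\end{prop}

\begin{proof}
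The irreducible components of $F$ are disjoint, and $G$ permutes them. Treating each orbit separately and replacing $G$ by the stabilizer of a component, we may assume that $F$ is irreducible. We may also assume that $\xi\ne0$. Let $K$ be the field of rational functions on $F$. By Lemma~\ref{free}, $K$ is a Galois extension of $K_0=K^W$ with group $W$.

\smallskip
\emph{Step 1: a larger Galois extension.}
Choose a nonzero rational section $s_i$ of $L_i$, and write $gs_i=c_i(g)s_i$ with $c_i(g)\in K^*$. Then
\begin{equation}\label{cocycle}
c_i(gg')=c_i(g)\cdot g\big(c_i(g')\big),\qquad c_i(h)=\rho_i(h)\quad\text{for }h\in H .
\end{equation}
The function $u_i=|s_i|^2\in K^*$ satisfies $g(u_i)=c_i(g)^2u_i$. So the rule $g(t_i)=c_i(g)t_i$ extends the action of $G$ on $K$ to the algebra
$$\widetilde K=K[t_1,\dots,t_n]/(t_1^2-u_1,\dots,t_n^2-u_n).$$
We have $\widetilde K^H=K$, hence $\widetilde K^G=K_0$, and $\dim_{K_0}\widetilde K=|G|$. Thus $\widetilde K$ is a product of fields which $G$ permutes transitively. Any one of them is a Galois extension $K'$ of $K_0$ containing $K$. Its Galois group is its stabilizer $G'\subset G$, which acts on $K$ in the given way.

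\smallskip
\emph{Step 2: the orbit space is the real locus of a projective surface.}
Consider the affine $\R$-scheme whose coordinate ring is the ring of polynomial functions on $F$. Let $U$ be the largest open subscheme which is smooth and on which $W$ acts freely. Then $U(\R)=F$, and $U\to U/W$ is finite and \'etale. The smooth integral surface $U/W$ has a real point, so it is geometrically integral. By resolution of singularities it is an open subscheme of a smooth projective surface $Z$ over $\R$, with function field $K_0$. We claim that
\begin{equation}\label{locus}
Z(\R)=F/W .
\end{equation}

Suppose not. Since $F$ is compact, $Z(\R)\setminus(F/W)$ is a nonempty open subset of the manifold $Z(\R)$, and so it is Zariski dense in $Z$. It therefore contains the image of a point $x\in U(\C)$ at which all the functions $c_i(g)$ and their $W$-translates are regular. The point $x$ is not real but its image is. Hence $\overline x=gx$ for some $g\in G\setminus H$. Conjugating again gives $g^2x=x$, so $g^2\in H$ and $g^{-1}x=\overline x$. Evaluating \eqref{cocycle} at $x$, we obtain
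$$\rho_i(g^2)=c_i(g)(x)\cdot c_i(g)(\overline x)=|c_i(g)(x)|^2\ge0\qquad\text{for all }i .$$
Thus $g^2=1$, contrary to (A1). This proves \eqref{locus}.

\smallskip
\emph{Step 3: the branch curve splits over $\C$.}
Choose $t\in K^*$ with $g(t)=(-1)^{\xi(g)}t$ for all $g\in G$, and put $f=t^2\in K_0$. On $Z$ write
$$\operatorname{div}f=B+2\Lambda,$$
where $B$ is the sum of the prime divisors along which $f$ has odd order. Since $U\to U/W$ is \'etale, $B$ does not meet $U/W$. By \eqref{locus}, $B$ has no real point.

Let $B_0$ be a component of $B$, with function field $k\supset\R$. We show that $-1$ is a square in $k$. Suppose not, and choose a place of $K'$ over $B_0$, with residue field $k'$. Its inertia group $I\subset G'$ is cyclic, say generated by $\sigma$. The action on a uniformizer identifies $I$ with a group of roots of unity in $k'$. This identification is equivariant for the decomposition group, which acts on $I$ by conjugation and maps onto $\operatorname{Gal}(k'/k)$; see \cite[Chapter IV, \S2]{se}.

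If $|I|\le2$, then $\sigma=\sigma^{-1}$. If $|I|\geq4$, then $k'$ contains $\C$ and $k$ does not. In that case some element of the decomposition group acts on $\C$ by complex conjugation. It inverts all roots of unity, and so it conjugates $\sigma$ to $\sigma^{-1}$. In both cases (A2) gives $\xi(\sigma)=0$. Hence $I$ fixes $t$, and $K_0(t)/K_0$ is unramified along $B_0$. This is impossible, because $t^2$ has odd order along $B_0$.

Consequently every component of $B$ splits over $\C$ into two distinct conjugate curves. Choosing one curve from each pair, we get $B=C+\overline C$ with $C$ as in Lemma~\ref{parity}.

\smallskip
\emph{Step 4: conclusion.}
The pull-back of $\Lambda$ to $U$ is the divisor of $t$. So $1/t$ trivializes the pull-back of $\mathcal O(\Lambda)$, and $W$ acts on this section by the character $(-1)^\xi$. The real line bundle given by $\mathcal O(\Lambda)$ on $Z(\R)=F/W$ therefore has first Stiefel--Whitney class $\xi$. Since $-2\Lambda$ is linearly equivalent to $B$, Lemma~\ref{parity} finishes the proof.
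\end{proof}

\begin{thm}\label{vanish}
For every admissible triple and every odd $\tau$, the homomorphism $\theta_\tau$ vanishes on $\fA^G_{\dim\tau+2}$.
\end{thm}

\begin{proof}
Let $X$ be an algebraic $G$-manifold of dimension $\dim\tau+2$. By Lemma~\ref{typed}, $F_\tau(X)$ is an algebraic $G$-manifold, and the determinants of the isotypic summands of $TX|_{F_\tau(X)}$ are algebraic $G$-line bundles. Since $\tau$ is odd, their types include a basis of $\Hom(H,\{\pm1\})$. Apply Proposition~\ref{key}.
\end{proof}

\begin{rem}
Step 3 says that the quaternion algebra $(f,-1)$ is unramified on $Z$. Unramified Brauer classes of quotient varieties go back to Saltman \cite{sa} and Bogomolov \cite{bo}, and classes which become trivial over the algebraic closure were studied by Demarche \cite{de}. Lemma~\ref{parity} is an elementary congruence in the spirit of the topological constraints on real algebraic cycles in \cite{bw}. Bogomolov's multiplier appears in oriented and unitary equivariant bordism, for a different purpose, in \cite{assu}.
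\end{rem}

\section{Proofs of Theorems~\ref{main} and~\ref{mono}, and of Corollary~\ref{connected}}\label{sec:ex}

Let $\Sigma$ be the connected sum of three projective planes, with
$$\pi_1(\Sigma)=\langle e_1,e_2,e_3\mid e_1^2e_2^2e_3^2\rangle .$$
The basis $x_1,x_2,x_3$ of $H^1(\Sigma;\Z_2)$ dual to the $e_i$ satisfies $\langle x_i^2,[\Sigma]\rangle=1$. In $\Gamma$ we have $(ab)^2=a^4b^2$, and hence $(ab)^2\,b^2\,(a^2)^2=1$. So
$$e_1\longmapsto ab,\qquad e_2\longmapsto b,\qquad e_3\longmapsto a^2$$
defines an epimorphism $\pi_1(\Sigma)\to\Gamma$. Let $\widetilde\Sigma\to\Sigma$ be the corresponding connected $\Gamma$-covering. The class $\xi$ of Example~\ref{gamma} pulls back to $x_1$, so
\begin{equation}\label{one}
\langle\xi^2,[\Sigma]\rangle=1 .
\end{equation}

Let $G=\Gamma\times G_{n-2}$ and $H=H_0\times G_{n-2}\cong G_n$. For a closed $H$-manifold $N$, put
$$\mathcal T(N)=(\widetilde\Sigma\times N)/H_0 ,$$
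where $H_0$ acts diagonally. Let $\Gamma$ act on the first factor and $G_{n-2}$ on the second. These actions descend because $H_0$ is central. The $G$-manifold $\mathcal T(N)$ is a bundle with fiber $N$ over the closed connected surface $\widetilde\Sigma/H_0$. The subgroup $H$ acts on each fiber as it does on $N$, and $W=\Gamma/H_0$ acts freely on the base with quotient $\Sigma$. The construction preserves disjoint unions and bordisms.

\begin{lem}\label{count}
Let $\tau$ be odd and $\dim N=\dim\tau$. Then $\theta_\tau(\mathcal T(N))$ is the number, modulo $2$, of $H$-fixed points of $N$ with tangent representation $\tau$.
\end{lem}

\begin{proof}
The surface $F_\tau(\mathcal T(N))$ consists of one copy of $\widetilde\Sigma/H_0$ for each such point. Each copy contributes $1$ by \eqref{one}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mono}]
Let $N$ represent a nonzero class of $\mathcal Z_n(G_n)$. By Theorem~\ref{stong} and Lemma~\ref{count}, $\theta_\tau(\mathcal T(N))=1$ for some faithful $n$-dimensional $\tau$. By Theorem~\ref{vanish}, the class of $\mathcal T(N)$ is not in $\fA^G_{n+2}$.
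\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $n=2$, so that $G=\Gamma$. Let $\rho_1,\rho_2,\rho_3$ be the nontrivial characters of $H_0$. The representation
$$\tau=\rho_1\oplus\rho_2\oplus(m-4)\rho_3$$
is odd. By Lemma~\ref{count} and Theorem~\ref{vanish}, it is enough to find a closed connected $H_0$-manifold $N$ of dimension $m-2$ in which exactly one fixed point has tangent representation $\tau$. The action on $\mathcal T(N)$ is then effective, since $\tau$ is faithful and $W$ acts freely on the base.

For $m\ne5$ take $N=\RP(\R\oplus\tau)$. Its isolated fixed points are $[\R]$, $[\rho_1]$ and $[\rho_2]$. Their tangent representations are
$$\tau,\qquad\rho_1\oplus(m-4)\rho_2\oplus\rho_3,\qquad(m-4)\rho_1\oplus\rho_2\oplus\rho_3,$$
and the last two differ from $\tau$. For $m=4$ this manifold is $\RP^2$.

For $m=5$ take the bundle $N=\RP(\R\oplus\rho_2\oplus(\gamma\otimes\rho_2))$ over the circle $\RP(\R\oplus\rho_1)$. The circle has two fixed points, both with tangent representation $\rho_1$. The fibers over them are $\RP(\R\oplus2\rho_2)$ and $\RP(\R\oplus\rho_2\oplus\rho_3)$. Among the fixed points of these two planes, exactly one has tangent representation $\rho_2\oplus\rho_3$ along the fiber.
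\end{proof}

\begin{proof}[Proof of Corollary~\ref{connected}]
Index the coordinates of $\C^{32}$ by $\Gamma$, and let $\Gamma$ permute them by left translation. Let $T\subset\mathrm U(32)$ be the diagonal torus, $J=T\rtimes\Gamma$, and $A\subset T$ the subgroup of elements of order dividing $5$.

Choose distinct positive integers $m(s)$ for $s\in\Gamma\setminus\{1\}$. Let $R$ be the representation of $J$ which has, for each ordered pair $g\ne g'$ in $\Gamma$, exactly $m(g^{-1}g')$ summands $\C$ with $T$-character $z_gz_{g'}^2$. Here $\Gamma$ permutes the summands by left translation of the pairs. For distinct ordered pairs, the summands are nonisomorphic irreducible real representations of $A$. Let $M$ be the $4$-manifold of Theorem~\ref{main}, with $J$ acting through $\Gamma$, and put
$$X=\mathrm U(32)\times_J\big(M\times\RP(\R\oplus R)\big).$$

Suppose that $A$ fixes the point $[k,y]$. Then $k^{-1}Ak\subset J$. As $\Gamma$ is a $2$-group, $k^{-1}Ak$ lies in $T$, and so it equals $A$. Thus $k$ normalizes the centralizer $T$ of $A$, and it determines a permutation $\pi$ of $\Gamma$. Also $y\in M\times\{[\R]\}$, since $R$ contains no $A$-invariant real line.

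The tangent representation of $A$ at $[k,y]$ is the sum of $\mathfrak u(32)/\mathfrak t$, of $\R^4$, and of $R$ twisted by $\pi$. It is isomorphic to the one obtained for $k=1$ exactly when $\pi(g)^{-1}\pi(g')=g^{-1}g'$ for all $g,g'$. This means that $\pi$ is a left translation, that is, $k\in J$. So the $A$-fixed points with this tangent representation form a copy of the $\Gamma$-manifold $M$. If $X$ were algebraically realizable, then $M$ would be too, by Lemma~\ref{typed}.
\end{proof}

\section{Abelian groups}\label{sec:ab}

\subsection{Three bordisms}
The induction will involve normal bundles, so we include bundles from the start. A \emph{system} $(M,\mathbf E)$ is a closed $G$-manifold with a finite list $\mathbf E=(E_1,E_2,\dots)$ of real $G$-vector bundles. Call it \emph{good} if it is bordant, as a system, to an algebraic $G$-manifold with algebraic $G$-bundles. Goodness is preserved by disjoint unions, products, inflation from a quotient group, and induction from a subgroup of finite index. In particular, we may always pass to a connected component and its stabilizer.

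A \emph{projective system over $Y$} is a manifold $\RP(\nu\oplus\R)$ with bundles of the form $E^0\oplus(E^1\otimes\gamma)$, where $\nu$, $E^0$ and $E^1$ are $G$-bundles over $Y$. This construction can be applied to a bordism, and it preserves algebraicity. Hence, if all systems on $Y$ are good, then all projective systems over $Y$ are good.

Let $D\subset M$ be a closed invariant hypersurface, and let $E^0$ be an invariant subbundle of $E|_D$. The sections of $E$ whose restrictions to $D$ lie in $E^0$ are the sections of another $G$-bundle. We call it the \emph{modification} of $E$ along $(D,E^0)$.

\begin{lem}\label{moves}
Let $(M,\mathbf E)$ be a system.
\begin{enumerate}
\item[(a)] Blowing up a closed invariant submanifold $Y$ and pulling back the bundles changes the bordism class by a projective system over $Y$.
\item[(b)] Modifying one of the bundles along $(D,E^0)$ changes the bordism class by a projective system over $D$.
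\item[(c)] If $z$ is a central involution of $G$, then $(M,\mathbf E)$ is bordant to a projective system over $M^z$.
\end{enumerate}
In each case $\nu$ is the normal bundle of the submanifold in question.
\end{lem}

\begin{proof}
If three compact $G$-manifolds with bundles $M_1,M_2,M_3$ have the same boundary, then the disjoint union of $M_1\cup M_2$, $M_2\cup M_3$ and $M_3\cup M_1$ bounds. For (a) and (b), let $M_2=D(\nu)$ be a tubular neighborhood, on which the bundles are pulled back from the zero section. Let $M_1$ be the closure of its complement.

For (a), let $M_3$ be the blow-up of $D(\nu)$. Then $M_2\cup M_3=\RP(\nu\oplus\R)$.

For (b), write $E|_D=E^0\oplus E^1$. Over $D(\nu)$ the modification is $E^0\oplus(E^1\otimes\nu^*)$, identified with $E$ on the boundary by the tautological section of $\nu$. Let $M_3$ be $D(\nu)$ with this bundle. Then $M_2\cup M_3$ is $\RP(\nu\oplus\R)$ with the bundle $E^0\oplus(E^1\otimes\gamma)$.

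For (c), remove an open tubular neighborhood of $M^z\times\{0\}$ from $M\times[-1,1]$, and divide by the free involution $(z,-1)$. The $G$-action and the bundles descend. The boundary consists of $(M,\mathbf E)$ and of $\RP(\nu\oplus\R)$ with the bundles $E_i^+\oplus(E_i^-\otimes\gamma)$, where $E_i^\pm$ are the eigenbundles of $z$ over $M^z$.
\end{proof}

Part (c) is the construction of Conner and Floyd \cite{cf}. For the use of blow-ups to simplify actions, see Wasserman \cite{wa}.

\subsection{Only the fiber matters}
We use the following form of canonical principalization, due to Bierstone and Milman \cite[Theorem 1.10 and \S13]{bm}. Let $G$ act analytically on a compact connected real analytic manifold, and let $\mathcal I$ be a nonzero invariant coherent sheaf of ideals. After finitely many blow-ups along closed invariant analytic submanifolds of positive codimension, the pull-back of $\mathcal I$ is locally generated by a monomial in the equations of finitely many smooth invariant hypersurfaces with normal crossings.

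\begin{prop}\label{fiber}
Let $G$ be abelian, and assume that all systems of dimension less than $d$ are good. Let $M$ be a closed connected $G$-manifold of dimension $d$, and let $H$ be the kernel of the action. Suppose that, for each $i$, the fibers of $E_i$ and $E_i'$ are isomorphic representations of $H$. Then $(M,\mathbf E)$ is good if and only if $(M,\mathbf E')$ is good.
\end{prop}

\begin{proof}
It is enough to replace one bundle $E$ by another bundle $E'$. Let $r$ be their rank. By \cite{ms}, we may take $M$ to be an invariant analytic submanifold of a representation. Smooth equivariant maps from $M$ to a representation can be approximated by polynomial ones, which become equivariant after averaging. Approximating the projections which define $E$ and $E'$ and taking spectral projections, we may assume that $E$ and $E'$ are analytic subbundles of product bundles.

Since $G$ is abelian, some point $y\in M$ has stabilizer $H$. An $H$-isomorphism $E'_y\to E_y$ extends to a smooth equivariant bundle map. Approximating this map in the same way, we get an analytic equivariant map $\phi\colon E'\to E$ which is invertible at $y$.

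Let $\mathcal I_k$ be the ideal generated by the $k\times k$ minors of $\phi$, and principalize the product $\mathcal I_1\cdots\mathcal I_r$. By Lemma~\ref{moves}(a), this does not affect goodness. Each $\mathcal I_k$ is now locally generated by a monomial. In the local ring of a point, some entry of $\phi$ generates $\mathcal I_1$, so it can be used to clear its row and column. Continuing in this way, we find local frames in which
\begin{equation}\label{smith}
\phi=\operatorname{diag}(\mu_1,\dots,\mu_r),\qquad\mu_1\mid\mu_2\mid\dots\mid\mu_r ,
\end{equation}
with monomials $\mu_i$.

If $\phi$ is not an isomorphism, then $\det\phi$ vanishes on a connected component of one of the smooth invariant hypersurfaces. Let $D$ be the orbit of this component, $x$ a local equation of $D$, and $k<r$ the generic rank of $\phi$ along $D$. Then $x$ divides $\mu_i$ exactly when $i>k$. The first $k$ vectors of the frame of $E$ span a subbundle $E^0\subset E|_D$. It is well defined and invariant, because it equals the image of $\phi$ on a dense open subset of $D$.

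The map $\phi$ factors through the modification of $E$ along $(D,E^0)$. The new map again has the form \eqref{smith}, with $\mu_i$ replaced by $\mu_i/x$ for $i>k$. This lowers the order of $\det\phi$ along $D$ and changes no other order. After finitely many modifications $\phi$ becomes an isomorphism. Now apply Lemma~\ref{moves}(b).
\end{proof}

\subsection{Proof of Theorem~\ref{abelian}}
By Theorem~\ref{reduction}, it suffices to show that every system $(M,\mathbf E)$ is good. We argue by induction on $\dim M$, for all compact abelian groups at once. Assume that $M$ is connected, and let $H$ be the kernel of the action.

\smallskip
\emph{Step 1: reduction to line bundles.}
Every complex character of $H$ extends to $G$. Hence every $2$-dimensional irreducible real representation of $H$ extends to $G$, and so does the sum of two copies of any real character. If a real character $\rho$ has odd multiplicity in $E_i$, then the determinant of the $\rho$-isotypic summand is a $G$-line bundle of type $\rho$.

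The types of real $G$-line bundles on $M$ form a subgroup of $\Hom(H,\{\pm1\})$. Choose $L_1,\dots,L_n$ whose types $\rho_1,\dots,\rho_n$ are a basis of this subgroup. By Proposition~\ref{fiber}, each $E_i$ may be replaced by the sum of a product bundle and of tensor products of the $L_j$. So it is enough to show that $(M,L_1,\dots,L_n)$ is good. The subgroup $\bigcap\ker\rho_j$ acts trivially on this system. After dividing by it, we have $H\cong G_n$.

\smallskip
\emph{Step 2: reduction to free actions.}
If some involution $z$ of $G$ lies outside $H$, then $M^z$ has smaller dimension than $M$, and Lemma~\ref{moves}(c) finishes the proof. So assume that $H$ contains all involutions of $G$.

Let $P\to M$ be the fiber product of the unit sphere bundles of the $L_j$. It is a $G$-manifold on which $H$ acts freely, with
\begin{equation}\label{assoc}
M=P/H,\qquad L_j=P\times_H\rho_j .
\end{equation}
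The stabilizers of points of $P$ contain no involution, so they are finite of odd order. Only finitely many of them occur. If $C$ is a subgroup of prime order in one of them, blow up $M^C$, which has positive codimension. The group $C$ preserves no real line in a normal space of $M^C$, so it acts freely on the blow-up. Do this for each such $C$ in turn. By Lemma~\ref{moves}(a), we may now assume that $G$ acts freely on $P$.

\smallskip
\emph{Step 3: free actions.}
The bordism class of the system \eqref{assoc} depends $\fN_*$-linearly on the class of $P/G$ in $\fN_*(BG)$. By \cite{cf}, this module is generated by any family of manifolds over $BG$ whose fundamental classes span $H_*(BG;\Z_2)$. Every class of $\fN_*$ has an algebraic representative \cite{mi}. So it suffices to find one such family for which the systems \eqref{assoc} are algebraic.

Write $G$ as a product of closed subgroups $C$ of the circle. Then $H$ is the product of the groups $C\cap\{\pm1\}$. By the K\"unneth formula we may take products of the following free $C$-manifolds, where $l\geq1$:
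\begin{enumerate}
\item[(i)] $C$ itself, if $C$ has odd order;
\item[(ii)] the spheres $S^{2l-1}\subset\C^l$, if $C=S^1$ or $C=\Z_{2k}$;
\item[(iii)] the hypersurfaces $\operatorname{Re}(z_1^k+\dots+z_l^k)=0$ in $S^{2l-1}$, if $C=\Z_{2k}$.
\end{enumerate}
In (iii) the polynomial defines a transverse section of the nontrivial real line bundle over the lens space $S^{2l-1}/C$. By Poincar\'e duality, its zero set represents the generator of $H_{2l-2}(BC;\Z_2)$. Hence the listed manifolds span $H_*(BC;\Z_2)$ in every case.

The manifold in (i) is a finite set. In (ii) and (iii), the quotient by $\{\pm1\}$ is $\RP^{2l-1}$ or a nonsingular algebraic hypersurface in it, and the associated line bundle is $\gamma$. So the resulting systems are algebraic. \qed

\section{Manifolds of dimension at most three}\label{sec:low}

In this section $G$ is finite.

\begin{lem}\label{circle}
Every system of dimension at most $1$ is good.
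\end{lem}

\begin{proof}
For a point this is clear. So let $G$ act on a circle $Y$. Using an invariant metric, identify $Y$ with $\RP(\R^2)$, where a double cover $\widehat G$ of $G$ acts orthogonally on $\R^2$. We show that every $G$-bundle $E$ on $Y$ is isomorphic to an algebraic one.

Choose an invariant orthogonal connection on $E$. Its holonomy once around $Y$ is a parallel automorphism $\mu$ of $E$. An element of $G$ conjugates $\mu$ to $\mu$ or to $\mu^{-1}$, according as it preserves or reverses the orientation of $Y$. Let $E^-=\ker(\mu+1)$, and let $E^+$ be its orthogonal complement.

On $E^+$ the principal logarithm of $\mu$ is defined. If $ds$ is the oriented length form of total length $1$, then the form $\log\mu\,ds$ is $G$-invariant. Adding it to the connection, with the appropriate sign, makes the holonomy trivial. Thus $E^+\cong Y\times V^+$, where $V^+$ is the space of parallel sections.

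The $\widehat G$-bundle $E^-\otimes\gamma$ already has trivial holonomy, so it is a product $Y\times V^-$. Hence $E^-\cong\gamma\otimes V^-$, which is an algebraic subbundle of $Y\times(\R^2\otimes V^-)$. The action of $\widehat G$ on $\R^2\otimes V^-$ factors through $G$.
\end{proof}

The next lemma is a standard transfer argument.

\begin{lem}\label{sylow}
Let $S$ be a Sylow $2$-subgroup of $G$. If all stabilizers in a closed $G$-manifold $M$ are $2$-groups, then $M$ is bordant to $G\times_SN$ for some closed $S$-manifold $N$.
\end{lem}

\begin{proof}
Singular bordism $\fN^G_*(-)$ is an equivariant homology theory, with $\fN^G_*(G/J)=\fN_*^J$; see \cite{st2}. Taking the product with $G/S$ defines a natural endomorphism of it.

Let $J$ be a $2$-subgroup of $G$. Every orbit $J/J'$ with $J'\ne J$ bounds. Indeed, if $J''\subset J$ contains $J'$ with index $2$, then $J/J'$ is the boundary of $J\times_{J''}[-1,1]$, where $J''$ acts by the sign character with kernel $J'$. As $G/S$ has odd cardinality, it is $J$-bordant to a point. So the endomorphism is the identity on $\fN_*^G(G/J)$.

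By the five lemma it is an automorphism on every finite $G$-CW complex whose stabilizers are $2$-groups, and in particular on $M$. The identity map of $M$ is therefore bordant to a map from some $G/S\times N\cong G\times_SN$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{low}]
By Theorem~\ref{reduction} it suffices to show that $M$, with the empty list of bundles, is good. By Lemma~\ref{circle}, we may assume that $M$ has dimension $2$ or $3$, and we may add projective systems over manifolds of dimension at most $1$. We may also assume that $M$ is connected and that the action is effective.

A nontrivial element of odd order acts near each of its fixed points as a rotation, with fixed set of codimension $2$. If $\dim M=2$, blow up all these fixed points. If $\dim M=3$, these fixed sets form finitely many circles. They cross at finitely many points, where their tangent lines are distinct. Blow up the crossing points first, and then the circles, which have become disjoint. A nontrivial rotation of odd order preserves no line in its plane. So all stabilizers are now $2$-groups. By Lemmas~\ref{moves}(a) and~\ref{sylow}, we may assume that $G$ is a $2$-group.

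Pass again to a connected manifold with an effective action. If $G$ is trivial, then $M$ is good by \cite{mi}. Otherwise $G$ has a central involution $z$, and by Lemma~\ref{moves}(c), $M$ is bordant to $\RP(\nu\oplus\R)$ over $M^z$. The part lying over components of dimension at most $1$ is good. A component of dimension $2$ occurs only when $\dim M=3$, and over it we have an $\RP^1$-bundle. Its structure group $\mathrm{PO}(2)\cong\mathrm O(2)$ acts linearly on the disc, so it bounds the associated disc bundle equivariantly.
\end{proof}

\section{A summary and further problems}\label{sec:sum}

Theorems~\ref{reduction}, \ref{main} and~\ref{low} combine into the following statement.

\begin{thm}
For an integer $m\ge0$ the following are equivalent.
\begin{enumerate}
\item[(1)] Every closed $m$-manifold with an action of a finite group is algebraically realizable.
\item[(2)] $\fA^G_m=\fN^G_m$ for every finite group $G$.
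\item[(3)] $\fA^\Gamma_m=\fN^\Gamma_m$.
\item[(4)] $m\le3$.
\end{enumerate}
\end{thm}

For vector bundles the threshold is lower. By Proposition~\ref{key} and \eqref{one}, the $\Gamma$-surface $\widetilde\Sigma/H_0$ has no algebraic model on which both line bundles $\widetilde\Sigma\times_{H_0}\rho_1$ and $\widetilde\Sigma\times_{H_0}\rho_2$ are algebraic. By the proof of Lemma~\ref{circle}, there is no such example in dimension $1$.

We do not determine all groups for which $(\star)$ holds, nor all obstructions. This leaves two problems.
\begin{enumerate}
\item[(P1)] Which finite groups satisfy $\fA^G_*=\fN^G_*$? Do all groups with abelian Sylow $2$-subgroups, and all groups of order less than $32$?
\item[(P2)] Compute $\fN^G_*/\fA^G_*$. Is it detected by unramified cohomology classes evaluated on fixed sets?
\end{enumerate}

\end{document}
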